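\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\wei}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Soliton Resolution for Small Solutions of Nonlinear Schr\"odinger Equations with Degenerate Excited States}
\author{Claude}
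\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the focusing cubic Schr\"odinger equation on $\R^3$ with a radial potential whose eigenvalues are a simple one, $e_0$, and a triple one, $e_1$, with $e_0<2e_1$. Under the usual lowest-order Fermi Golden Rule, we prove that every small $H^1$ solution is asymptotically a free wave plus a single standing wave, modulo phase and rotation. For odd solutions, neither a Golden Rule nor any condition on the even spectrum is needed. The main obstacle is a family of precessing states, which couple to radiation only at an order that tends to infinity as the amplitude tends to zero. We show by a positivity argument that this coupling never vanishes.
\end{abstract}

\section{Introduction}

This paper concerns small solutions $\psi:\R\times\R^3\to\C$ of
\begin{equation}\label{NLS}
i\partial_t\psi=H\psi+\lambda|\psi|^2\psi,\qquad H=-\Delta+V,\quad\lambda=\pm1,
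\end{equation}
with a radial potential $V$. The mass and the energy,
\[
\M[\psi]=\int|\psi|^2,\qquad \E[\psi]=\int\tfrac12|\nabla\psi|^2+\tfrac12V|\psi|^2+\tfrac\lambda4|\psi|^4,
\]
are conserved, so small $H^1$ data give global solutions which stay small. The equation is invariant under the group $\G=U(1)\times O(3)$ of phase and orthogonal transformations. Standing waves $e^{-iEt}Q(x)$ bifurcate from the eigenvalues of $H$, and one expects every small solution to split into one of them and a free wave. A radial potential makes every eigenvalue with non-zero angular momentum degenerate. We treat the first such case.

\medskip\noindent{\bf Assumption A1:} {\it $V$ is real, smooth and radial, $|\nabla^kV|\le C\wei x^{-10}$ for $k\le2$, and $0$ is neither an eigenvalue nor a resonance of $H$.}

\medskip\noindent{\bf Assumption A2:} {\it On odd functions, $H$ has exactly one eigenvalue $e_1<0$. Its eigenspace $\bV$ has an orthonormal basis $\phi_j=x_j\varphi(|x|)$, $j=1,2,3$.}

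\medskip
Put $\phi_\pm=(\phi_1\pm i\phi_2)/\sqrt2$ and $I=\int|\phi_+|^4$. Gustafson and Phan \cite{GP} found two branches of standing waves bifurcating from $e_1$. Modulo $\G$, they are the \emph{real excited states}, close to multiples of $\phi_1$, and the \emph{vortices}, close to multiples of $\phi_+$.

These are not the only candidates for the asymptotic state. For $\psi\approx z_+\phi_++z_-\phi_-$, the leading equations are
\[
i\dot z_\pm=e_1z_\pm+\lambda I\big(|z_\pm|^2+2|z_\mp|^2\big)z_\pm .
\]
Their general solution describes a profile rotating about the $x_3$-axis with angular velocity $\Omega=\frac\lambda2I(|z_-|^2-|z_+|^2)$. Such states are called azimuthons in optics \cite{Z}. The $m$-th angular harmonic of a rotating profile has frequency $E+\Omega m$, with $E\approx e_1$. At amplitude $\ep$ we have $\Omega=O(\ep^2)$, so this frequency reaches the continuous spectrum only for $|m|\gtrsim\ep^{-2}$. No Fermi Golden Rule of fixed order can therefore decide whether these states radiate. Our first result says that, in the focusing case, they always do. Let
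\[
\|f\|_Y=\|\wei x^{0.4}f\|_{H^1}+\|\wei x^{1.9}f\|_{L^\infty}.
\]

\begin{theorem}[Rigidity of small odd solutions]\label{rigid}
Let $\lambda=-1$ and assume A1 and A2. If $u$ is an odd solution of \eqref{NLS} on $\R$ and $\sup_t\|u(t)\|_Y$ is sufficiently small, then $u$ is zero, a real excited state, or a vortex.
\end{theorem}

We now turn to general solutions. Resolution of small solutions was proved for one simple eigenvalue by Gustafson, Nakanishi and Tsai \cite{GNT}, and for two by Tsai and Yau \cite{TY} and Soffer and Weinstein \cite{SW}. Cuccagna and Maeda \cite{CM1,CM2} treated any number of simple eigenvalues in the energy space, under non-resonance and Golden Rule hypotheses; the mechanism goes back to Sigal \cite{S}. They point out in \cite{CM2} that their hypotheses exclude the multiple eigenvalues of radial potentials. To our knowledge, the results allowing such eigenvalues concern neighbourhoods of ground states \cite{GW,C}, or special solutions. In particular, \cite{GP} constructs finite-codimension families converging to the excited states above.

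\medskip\noindent{\bf Assumption A3:} {\it On even functions, $H$ has exactly one eigenvalue $e_0$, which is simple, with normalized eigenfunction $\phi_0>0$. Moreover $e_0<2e_1$, and}
\begin{equation}\label{FGR}
\lim_{s\to0+}\Im\big\langle\phi_0\phi_+^2,(H-2e_1+e_0-is)^{-1}\phi_0\phi_+^2\big\rangle>0 .
\end{equation}

Assumptions A1--A3 follow from the hypotheses of \cite{GP} in the resonant case. The standing waves bifurcating from $e_0$ are the \emph{ground states}.

\begin{theorem}[Soliton resolution]\label{main}
Let $\lambda=-1$ and assume A1 and A2. Suppose either that A3 holds or that $\psi(0)$ is odd. If $\|\psi(0)\|_{H^1}$ is sufficiently small, then there are $\psi_+\in H^1$ and a profile $Q$, which is zero, a ground state, a real excited state or a vortex, such that
\[
\lim_{t\to\infty}\ \inf_{g\in\G}\|\psi(t)-gQ-e^{it\Delta}\psi_+\|_{H^1}=0 .
\]
Moreover $\M[\psi]=\M[Q]+\|\psi_+\|_2^2$ and $\E[\psi]=\E[Q]+\frac12\|\nabla\psi_+\|_2^2$.
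\end{theorem}

Golden Rule conditions of finite order are known to produce instability of spectrally stable vortices \cite{CM3}. The following instability requires no such condition.

\begin{corollary}[Selection of the real branch]\label{select}
Let $\lambda=-1$ and assume A1 and A2. There is an open set of odd data, whose closure in $H^1$ contains all sufficiently small vortices, for which $Q$ in Theorem \ref{main} is a non-zero real excited state.
\end{corollary}

\begin{remark}
The sign of $\lambda$ is used only in Section \ref{rot}. For $\lambda=+1$, the proof shows that $\psi(t)-e^{it\Delta}\psi_+$ approaches the set of profiles of standing and rigidly rotating waves. We do not know whether rotating waves exist in that case. When $e_0>2e_1$, we cover only odd solutions. No rate of convergence is claimed.
\end{remark}

Section \ref{lin} contains linear estimates. They use a splitting into incoming and outgoing waves, in the tradition of Enss \cite{E} and Tao \cite{T1}. In Section \ref{rel} we show that small localized odd solutions rotate rigidly. Section \ref{rot} excludes the rotation: up to negligible errors, the angular harmonics of a rotating profile are positive, so the first harmonic in the continuum has a positive radiation amplitude. Section \ref{pf} reduces Theorem \ref{main} to Theorem \ref{rigid}. The reduction to a rigidity statement, and the use of virial identities with growing weights, follow ideas found in \cite{T2}.

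\section{Some notation and definitions}\label{not}

\begin{itemize}
\item[(1)] We write $\wei{f,g}=\int\bar fg$, $N(u)=\lambda|u|^2u$, $L=-ix\times\nabla$, and $r=|x|$. Cylindrical coordinates are $(\rho,\theta,x_3)$. The spaces $L^2_s$ and $H^1_s$ carry the weight $\wei x^s$, so that
\begin{equation}\label{prod}
\|fgh\|_{H^1_{4.2}}\les\|f\|_Y\|g\|_Y\|h\|_Y .
\end{equation}
A function of $(t,x)$ is \emph{localized} if it lies in $L^\infty_tL^2_{0.4}$.

\item[(2)] $P_1$ and $P_c$ are the projections onto $\bV$ and onto the continuous subspace of $H$. We identify $\bV$ with $\C^3$ through the $\phi_j$. The function $\varphi$ has no zeros, since $e_1$ is the lowest eigenvalue of angular momentum one. So we may write $\phi_\pm=\phi e^{\pm i\theta}$ with $\phi>0$ off the axis.

\item[(3)] $D_\mu$, $D_{\le\mu}$, $D_{>\mu}$ are smooth radial Littlewood--Paley projections, with $\mu$ dyadic. $\mathcal P$ is the projection onto angular momentum one, and $T=D_{\le1}\mathcal P$.

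\item[(4)] Under A1 one has $\|e^{-itH}P_c\|_{L^1\to L^\infty}\les|t|^{-3/2}$ \cite{GS}. Hence the Strichartz estimates hold for $e^{-itH}P_c$, as they do for $e^{it\Delta}$, including the endpoint $L^2_tL^6_x$ and its dual \cite{KT}.

\item[(5)] Let $\zeta$ be a small element of $\C\phi_0$, of $\{e^{i\al}p:p\in\R^3\}\subset\bV$, or of $\{z\in\bV:z\cdot z=0\}$. The corresponding eigenvalue $e_j$ is simple in the symmetry class of $\zeta$. The Lyapunov--Schmidt reduction \cite{GNT,GP} gives a unique small standing wave $Q[\zeta]=\zeta+\Phi(\zeta)$ in that class, with $\Phi=P_c\Phi$ and frequency $E(\zeta)$. These are the three branches above. The map $\Phi$ commutes with $\G$ and with conjugation. In every polynomially weighted $H^2$ norm,
\[
\|D^k\Phi(\zeta)\|\les|\zeta|^{3-k},\qquad|D^k(E(\zeta)-e_j)|\les|\zeta|^{2-k}\qquad(k\le2).
\]
Along each branch, $\M$ increases strictly with $|\zeta|$, and $d\E=\frac12E\,d\M$.
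\end{itemize}

\section{Linear Estimates for Localized Solutions}\label{lin}

In this section and the next, the norm of a time-dependent function includes the supremum over $t$, unless another time norm is shown.

Choose a finite symmetric set of unit vectors $\mathbf n$, and smooth symbols $\chi_{\mathbf n}$ homogeneous of degree zero, such that $\sum\chi_{\mathbf n}=1$, $\chi_{-\mathbf n}(\xi)=\chi_{\mathbf n}(-\xi)$, and $\xi\cdot\mathbf n\ge|\xi|/2$ on the support of $\chi_{\mathbf n}$. Choose a smooth $\vartheta$ with $\vartheta(s)+\vartheta(-s)=1$ and $\vartheta=0$ for $s\le-1$. The operators $\Pi_\pm=\sum\vartheta(\pm x\cdot\mathbf n)\chi_{\mathbf n}(-i\nabla)$ sum to the identity, preserve parity, and are bounded on $L^2$ and $L^6$. Set
\[
\K F(t)=-i\int_{-\infty}^t\Pi_-e^{i(t-s)\Delta}F(s)\,ds+i\int_t^\infty\Pi_+e^{i(t-s)\Delta}F(s)\,ds .
\]
If $(i\partial_t+\Delta)w=F$, then Duhamel's formula gives, for $t_0\le t\le t_1$,
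\begin{equation}\label{inout}
w(t)=\Pi_-e^{i(t-t_0)\Delta}w(t_0)+\Pi_+e^{i(t-t_1)\Delta}w(t_1)+\K(1_{[t_0,t_1]}F)(t).
\end{equation}
By the Strichartz estimates, $\K$ maps $L^2_tL^{6/5}$ to $L^\infty_tL^2\cap L^2_tL^6$.

\begin{lemma}\label{Kest}
For $\mu\ge1$ we have $\|\K D_{>\mu}F\|_2\les\mu^{-1}\|F\|_{L^2_3}$. If $F$ is odd, then
\begin{gather*}
\|\K F\|_2\les\|F\|_{L^2_{2.1}},\qquad\|\K F\|_Y\les\|F\|_{H^1_3},\qquad\|\K F\|_{H^{\sigma+3/4}}\les\|\wei x^3F\|_{H^\sigma}\quad(\sigma=0,\tfrac34),\\
\|\K(1-T)F\|_{L^2_{2.1}}+\|\K\Delta TF\|_{L^2_{2.1}}\les\|F\|_{L^2_{4.2}} .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\nu=\min(\mu,1)$. For $\tau\ge0$, $0<a<b$ and $p=2,\infty$, we claim that
\begin{equation}\label{prop}
\|\wei{\nu x}^a\Pi_\mp e^{\pm i\tau\Delta}D_\mu f\|_p\les\mu^{3/2-3/p}\wei{\nu\mu\tau}^{a-b}\|\wei{\nu x}^bD_\mu f\|_2 .
\end{equation}
Restrict $x$ to a dyadic shell $\wei{\nu x}\sim R$, and put $d=R/\nu+\mu\tau$. If $\nu d\les1$, use unitarity and Bernstein's inequality. Otherwise these two facts bound the contribution of the part of $D_\mu f$ in $|y|>cd$, with a factor $R^a(\nu d)^{-b}$. For $|y|\le cd$, the cutoffs in $\Pi_\mp$ imply $|x-y\mp2\tau\xi|\gtrsim d$. Integration by parts then bounds the kernel by $C_k\mu^3(\mu d)^{-k}$ for every $k$. Summing over $R$ proves \eqref{prop}.

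Integrating in $\tau$, we get, for $b>a+1$,
\begin{equation}\label{dyad}
\|\wei{\nu x}^a\K D_\mu F\|_p\les\mu^{3/2-3/p}(\nu\mu)^{-1}\|\wei{\nu x}^bD_\mu F\|_2 .
\end{equation}
Each derivative on the left costs a factor $\wei\mu$. Summing over $\mu\ge1$ gives the high-frequency part of all the assertions.

Now let $\mu\le1$, and suppose that $F$ contains only angular momenta $\ell\ge k$. If $b\le s$ and $s\ne k+3/2$, then
\begin{equation}\label{mom}
\|\wei{\mu x}^bD_\mu F\|_2\les\mu^{\min(s,k+3/2)}\|F\|_{L^2_s}.
\end{equation}
This is immediate for the part of $F$ in $|y|>1/\mu$. The other part has vanishing moments of order less than $k$, so we may subtract the corresponding Taylor polynomial from the kernel of $D_\mu$, and \eqref{mom} follows by Cauchy--Schwarz. Use \eqref{mom} with $k=1$ for odd $F$, and with $k=3$ for $(1-\mathcal P)F$. Since $\wei x\le\mu^{-1}\wei{\mu x}$, each of the required low-frequency terms is $O(\mu^{0.1})$ by \eqref{dyad}, and we can sum.
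\end{proof}

\begin{lemma}\label{slave}
If $w$ is odd and localized, and $(i\partial_t-H)w=F$ on $\R$, then
\begin{gather*}
\|P_cw\|_2\les\|F\|_{L^2_{2.1}},\qquad\|P_cw\|_Y\les\|F\|_{H^1_3},\\
\|(1-T)w\|_{L^2_{2.1}}+\|T\partial_tw\|_{L^2_{2.1}}\les\|F\|_{L^2_{4.2}}+\|w\|_2 .
\end{gather*}
\end{lemma}

\begin{proof}
Linear waves tend to zero locally in $L^2$. So, for a localized function, the boundary terms in Duhamel's formula and in \eqref{inout} tend weakly to zero as $t_0\to-\infty$ and $t_1\to\infty$. Let $\eta=P_cw$. The dispersive estimate gives $\|\eta\|_{L^2+L^\infty}\les\|F\|_{L^1\cap L^2}$. Also $\eta=\K(V\eta+P_cF)$, and the first bound follows from Lemma \ref{Kest}. For the second, apply that lemma with $\sigma=0$ and then $\sigma=\frac34$ to control $\eta$ in $H^{3/2}$. This controls $V\eta$ in $H^1_3$, and hence $\eta$ in $Y$. For the third, put $F'=Vw+F$. Then $(1-T)w=\K(1-T)F'$ and $T\partial_tw=i\K\Delta TF'-iTF'$.
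\end{proof}

\section{Localized Odd Solutions Rotate Rigidly}\label{rel}

\begin{proposition}\label{releq}
Let $\lambda=\pm1$ and assume A1 and A2. Let $u\ne0$ be an odd solution on $\R$ with $\|u\|_Y$ small, and put $\ep=\sup_t|P_1u|$. Then $u$ is a real excited state, or a vortex, or, after a rotation,
\begin{equation}\label{rotating}
u(t)=e^{-it(E+\Omega L_3)}Q,\qquad P_1Q=a\phi_++b\phi_-,\qquad ab\ne0,
\end{equation}
where $Q$ is even in $x_3$, $|E-e_1|\les\ep^2$ and $0<|\Omega|\les\ep^2$.
\end{proposition}

Write $u=z+\eta$ with $z=P_1u$. Lemma \ref{slave} and \eqref{prod} give $\|u\|_Y\les\ep$ and $\|\eta\|_Y\les\ep^3$. For another odd solution $u'$ of size $O(\ep)$, they give
\begin{equation}\label{lip}
\|P_c(u-u')\|_Y\les\ep^2\sup_t|P_1(u-u')| .
\end{equation}
Taking difference quotients in time and in rotations, we obtain
\begin{equation}\label{der}
\|\partial_tu\|_Y+\|Lu\|_Y+\|L_3^2u\|_Y\les\ep,\qquad\|L\eta\|_Y\les\ep^3 .
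\end{equation}
(For $L_3^2u$, apply Lemma \ref{slave} to difference quotients of $L_3u$.) Thus $u(t)\in H^2$, and the angular momentum $J=\wei{u,Lu}$ is conserved. Rotate so that $J=(0,0,|J|)$. Mass conservation gives $|z|^2=\ep^2+O(\ep^6)$ at all times.

Write $z=e^{i\al}(p+iq)$, where $p,q\in\R^3$ are orthogonal and $|p|\ge|q|$. Then
\[
S:=\wei{z,Lz}=2p\times q=J-\wei{\eta,L\eta}=J+O(\ep^6).
\]

\subsection{Reflection symmetry}

Let $\sigma$ be the reflection $x_3\mapsto-x_3$. It anticommutes with $L_1$ and $L_2$. We show that $u=\sigma u$, unless $J=0$, in which case $u$ is a real excited state. By \eqref{lip}, the identity $u=\sigma u$ follows from $z_3\equiv0$.

\medskip\noindent\emph{Case 1: $|J|\ge\ep^2/2$.} For $j=1,2$, we have
\[
|S_j|=|\wei{\eta,L_j\eta}|\les\ep^3\|\eta-\sigma\eta\|_2\les\ep^5\sup|z_3| .
\]
Since $z\cdot S=0$ and $S_3\sim\ep^2$, this gives $|z_3|\les\ep^4\sup|z_3|$. Hence $z_3\equiv0$.

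\medskip\noindent\emph{Case 2: $|J|<\ep^2/2$.} Now $|q|\le|p|/3$, and
\[
\zeta:=e^{i\al}p=\tfrac12\Big(z+\frac{z\cdot z}{|z\cdot z|}\,\bar z\Big)
\]
is a smooth function of $z$. Regard $\Psi=Q[\zeta]$, $\Phi=P_c\Psi$ and $E=E(\zeta)$ as functions of $z$. Put $\xi=u-\Psi$, so that $|P_1\xi|=|q|$. The standing wave equation gives
\[
\dot z+iEz=-i\big[(e_1-E)P_1\xi+P_1(N(\Psi+\xi)-N(\Psi))\big],
\]
and, by phase invariance,
\[
(i\partial_t-H)P_c\xi=P_c(N(\Psi+\xi)-N(\Psi))-iD\Phi(z)[\dot z+iEz]=:\mathcal F(z,\xi).
\]
The map $\mathcal F$ commutes with $\sigma$. At each time it satisfies $\|\mathcal F(z,\xi)\|_{H^1_3}\les\ep^2\|\xi\|_Y$ and
\[
\|\mathcal F(z,\xi)-\mathcal F(\sigma z,\sigma\xi)\|_{H^1_3}\les\ep^2\|\xi-\sigma\xi\|_Y+\ep\|\xi\|_Y|z-\sigma z| .
\]
Let $q_*=\sup|q|$ and $d=\sup(|q_3|+q_*|p_3|/\ep)$. Lemma \ref{slave} yields
\begin{equation}\label{xi}
\|P_c\xi\|_Y\les\ep^2q_*,\qquad\|P_c(\xi-\sigma\xi)\|_Y\les\ep^2d .
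\end{equation}
Since $\Phi$ is real up to a phase, $\wei{\Phi,L\Phi}=0$. Therefore
\begin{equation}\label{JS}
J-S=\Re\wei{P_c\xi,L(\eta+\Phi)}=O(\ep^5q_*).
\end{equation}
As $|S|=2|p||q|$, it follows that $|q|\sim q_*\sim|J|/\ep$ at all times. If $J=0$, then $\xi=0$ and $\dot z=-iEz$, so $u$ is a real excited state.

Suppose $J\ne0$, so that $S_3\sim\ep q_*$. In the first two components of \eqref{JS}, each term contains the $\sigma$-odd part of $P_c\xi$ or of $\Phi$. By \eqref{der} and \eqref{xi},
\[
|S_1|+|S_2|\les\ep^3\cdot\ep^2d+\ep^2q_*\cdot\ep^2|z-\sigma z|\les\ep^5d .
\]
The relations $p\cdot S=q\cdot S=0$ now give $d\les\ep^4d$. Hence $z_3\equiv0$.

\subsection{Proof of Proposition \ref{releq}}

We may assume $J\ne0$. Then $z=z_+\phi_++z_-\phi_-$ with $|z_+|\sim\ep$. Let $f=(L_3-1)u$ and $b_*=\sup|z_-|$. We have $P_1f=-2z_-\phi_-$, and \eqref{lip} gives $\|P_cf\|_Y\les\ep^2b_*$. The spectrum of $L_3$ consists of integers, so $|\wei{\eta,P_cf}|\le\|P_cf\|_2^2$. Thus
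\[
\M-|J|=2|z_-|^2+O(\ep^4b_*^2),
\]
and $|z_-|\sim b_*$ at all times.

Put $N_\pm=\wei{\phi_\pm,N(u)}$. Then $|N_+|\les\ep^3$ and $|N_-|\les\|(L_3-1)N(u)\|_2\les\ep^2b_*$. Define
\[
\omega_\pm(t)=e_1+\Re\frac{N_\pm}{z_\pm},\qquad\Omega=\frac{\omega_+-\omega_-}2,\qquad\Lambda=\omega_++\Omega(L_3-1),\qquad w=(i\partial_t-\Lambda)u .
\]
If $b_*=0$, then $f=0$; we set $\Omega=0$ and omit the terms with index $-$. The function $w$ is localized, by \eqref{der}. We show that it vanishes.

The components $w_\pm$ of $P_1w$ are purely imaginary multiples of $z_\pm$. Conservation of $\M$ and $J$ gives $\Im\wei{u,w}=\Im\wei{f,w}=0$. The second identity bounds $w_-$, and the first then bounds $w_+$:
\begin{equation}\label{wd}
|w_+|+|w_-|\les\ep^2\|P_cw\|_2 .
\end{equation}
By the chain rule, $G=(i\partial_t-\Lambda)N(u)$ satisfies $|G|\le3|u|^2|w|$. Moreover
\[
i\partial_t(N_\pm/z_\pm)=\big(\wei{\phi_\pm,G}-N_\pm w_\pm/z_\pm\big)/z_\pm .
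\]
Hence
\begin{equation}\label{om}
\ep|\dot\omega_+|+b_*|\dot\Omega|\les\ep^2\|w\|_2 .
\end{equation}

We have $(i\partial_t-H)w=G-i\dot\Lambda u$. The last term decays too slowly for Lemma \ref{slave}, so we modify $w$. On the range of $\mathcal P$, the operator $\Lambda$ equals $e_1+O(\ep^2)$. Put $c=e_1\Lambda^{-1}-1$ there, and $\wt w=w+cTw$. Using $\Lambda u+w=i\partial_tu$, we compute
\[
(i\partial_t-H)\wt w=(1+cT)G+c[T,V]w-i\dot\Lambda(1-T)u+e_1\Lambda^{-2}\dot\Lambda T\partial_tu .
\]
The first two terms are $O(\ep^2\|w\|_2)$ in $L^2_{2.1}$. So are the last two. Indeed $\dot\Lambda u=\dot\omega_+u+\dot\Omega f$, and we can use \eqref{om} together with the third estimate of Lemma \ref{slave}, applied to $u$ and to $f$. That lemma now gives $\|P_c\wt w\|_2\les\ep^2\|w\|_2$. Together with \eqref{wd}, this implies $w=0$. By \eqref{om}, $\Lambda$ is constant.

If $b_*=0$, then $u$ is a vortex. Otherwise \eqref{rotating} holds, and it remains to see that $\Omega\ne0$. With $R_\pm=\wei{\phi_\pm,N(u)-N(z)}$, we have
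\[
2\Omega=-\lambda IS_3+\Re\big(R_+/z_+-R_-/z_-\big).
\]
In Case 1, $S_3\sim\ep^2$. The last term is $O(\ep^4)$, because $|R_+|\les\ep^5$ and $|R_-|\les\|(L_3-1)(N(u)-N(z))\|_2\les\ep^4b_*$. In Case 2, $S_3\sim\ep q_*$ and $|z_\pm|\sim\ep$. The last term vanishes when $u$ is replaced by $\Psi$, so it is $O(\ep^3q_*)$ by \eqref{xi}. In both cases $\Omega\ne0$. \qed

\section{Nonexistence of Rotating Excited States}\label{rot}

We prove Theorem \ref{rigid} by excluding \eqref{rotating} when $\lambda=-1$. After applying an element of $\G$, we may assume that $\Omega>0$ and $0<a,b\le\ep$. Expand
\[
Q=\sum_{m\text{ odd}}q_m(\rho,x_3)e^{im\theta}.
\]
The function $\sum\bar q_me^{im\theta}$ generates a solution with the same $P_1$-component. By \eqref{lip}, the $q_m$ are therefore real. We regard them as axisymmetric functions on $\R^3$, even in $x_3$. With $H_m=H+m^2/\rho^2$ and $\omega_m=E+\Omega m$, they satisfy
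\begin{equation}\label{chan}
(H_m-\omega_m)q_m=F_m:=\sum_{m_1-m_2+m_3=m}q_{m_1}q_{m_2}q_{m_3}.
\end{equation}
A \emph{triple} for $m$ is an index of this sum.

Let $n$ be the least odd integer with $\omega_n>0$. Then $n\gtrsim\ep^{-2}$, $\Omega\sim1/n$, and $\omega_n\le2\Omega$. There is no upper bound for $n$ in terms of $\ep$, so all estimates must be uniform in $n$. Call $m$ \emph{low} if $m<n/2$, and \emph{high} otherwise. All negative $m$ are low, and
\begin{equation}\label{gap}
-\omega_m\ge\tfrac14|e_1|(1+|m|/n)\qquad\text{for low }m .
\end{equation}
The expected size of $q_m$ is $\al_m=a^{|m+1|/2}b^{|m-1|/2}$. Put $\al_m(K)=K^{|m|}\al_m$. For every triple,
\begin{equation}\label{alg}
\prod_i\al_{m_i}(K)\le(K\ep)^{d}\al_m(K),\qquad d=\sum_i|m_i|-|m|\ge0,
\end{equation}
with equality when $d=0$.

\subsection{Weighted estimates in each channel}

We use the weights
\[
W=\max(1,r/r_0),\qquad\chi=(1+r^2/n^2)^{\gamma n}.
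\]
Here $r_0$ is large and $\gamma\le1/8$ is small, both depending only on $V$, and $r^2|V|\le1/8$ for $r\ge r_0$. For large $n$,
\begin{equation}\label{chi}
\chi'/\chi\le\gamma,\qquad r/\sqrt n\les\chi\le2W^{n/2-1}.
\end{equation}

\begin{lemma}\label{low}
Let $m$ be low, and let $\Theta$ be radial with $|\Theta'|\le|m|r^{-1}1_{r>r_0}+\chi'/\chi$. Let $G$ be axisymmetric and even in $x_3$. If $|m|=1$, suppose also that $|\wei{\phi,G}|/\|G\|_2$ is sufficiently small. Then
\begin{equation}\label{coer}
\wei{G,(H_m-\omega_m-\Theta'^2)G}\gtrsim\|G\|_{H^1}^2 .
\end{equation}
Moreover, for $e^\Theta=W^\sigma\min(\chi,A)$ with $0\le\sigma\le|m|$ and $1\le A\le\infty$,
\begin{equation}\label{agmon}
\|e^\Theta(q_m-1_{|m|=1}\al_m\phi)\|_{H^1}\les\|e^\Theta F_m\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $m_0$ with $m_0^2\ge\sup r^2|V|$. We have $\Theta'^2\le m^2r^{-2}1_{r>r_0}+4\gamma|m|/n+\gamma^2$. For $|m|>m_0$, \eqref{gap} gives
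\[
m^2/\rho^2+V-\omega_m-\Theta'^2\ge c-1/(8r^2),
\]
and \eqref{coer} follows from Hardy's inequality. For $|m|\le m_0$, the term $\Theta'^2$ is small, and A2 gives $H_m\ge0$ on the functions considered, apart from the direction $\phi$ when $|m|=1$. This proves \eqref{coer}.

For \eqref{agmon} we use Agmon's argument \cite{A}. Truncate $\Theta$ from above, apply \eqref{coer} to $G=e^\Theta(q_m-1_{|m|=1}\al_m\phi)$, and remove the truncation. When $|m|=1$, the source is $F_m-\wei{\phi,F_m}\phi$, and $e^\Theta\phi$ is bounded in $H^1$. In that case $\wei{\phi,G}=\wei{(1-e^{-\Theta})\phi,G}$ is small, as required.
\end{proof}

\begin{lemma}\label{high}
For high $m$ and $1\le\sigma\le m$,
\[
\|W^\sigma q_m\|_6\les\|W^\sigma F_m\|_2+\sigma^{-1/2}\|rW^\sigma F_m\|_2 .
\]
\end{lemma}

\begin{proof}
Expand $q_me^{im\theta}$ in spherical harmonics of degree $\ell\ge m$. Each coefficient is $g(r)/r$, where
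\[
-g''+\big(\ell(\ell+1)r^{-2}+V-\omega_m\big)g=h .
\]
Let $0\le\sigma\le m$ and $\delta>0$. Put $e^\Theta=(r/(1+\delta r))^\sigma$, $\mathfrak p=\int_0^re^{2\Theta}$, and $G=e^\Theta g$. Multiply the equation by $2\mathfrak pg'+\mathfrak p'g$ and integrate. Since $\mathfrak p$ grows linearly and $g\in H^1$, the boundary terms vanish along a sequence. The terms containing $\omega_m$ cancel, and
\[
2\int G'^2+\int\Big(\Theta''+\frac{\mathfrak p}{\mathfrak p'}\cdot\frac{2\ell(\ell+1)-r^3V'}{r^3}\Big)G^2=\int h\,(2\mathfrak pg'+\mathfrak p'g).
\]
Here $\Theta''\ge-\sigma/r^2$ and $r/(2\sigma+1)\le\mathfrak p/\mathfrak p'\le r$. As $m$ is large,
\[
2\ell(\ell+1)-\sigma(2\sigma+1)-r^3V'\ge\tfrac12\big(\ell(\ell+1)-m^2\big).
\]
So the second integral is non-negative, and $\|G'\|\le C_\sigma\|r^{\sigma+1}h\|$ uniformly in $\delta$. Let $\delta\to0$. Then $G=r^\sigma g$, and the right side becomes $(2\sigma+1)^{-1}\int r^{\sigma+1}h\,(2G'+G/r)$. By Hardy's inequality,
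\[
2(2\sigma+1)\|G'\|^2+\tfrac12\big(\ell(\ell+1)-m^2\big)\|G/r\|^2\le4\|r^{\sigma+1}h\|\,\|G'\| .
\]
Sum over $\ell$. Since $m^2/\rho^2\ge m^2/r^2$, the second term controls the polar derivative of the axisymmetric function $r^\sigma q_m$. Sobolev's inequality gives
\[
\|r^\sigma q_m\|_6\les\|\nabla(r^\sigma q_m)\|_2\les(1+\sigma)^{-1/2}\|r^{\sigma+1}F_m\|_2 .
\]
Add this estimate, divided by $r_0^\sigma$, to the one for exponent $0$, and use $r\le r_0W^\sigma$.
\end{proof}

\subsection{Upper bounds}

\begin{lemma}\label{upper}
If $K$ is large and $K\ep\le1$, then, with a constant independent of $K$,
\[
\sum_m\frac{\|W^{|m|}q_m\|_6}{\al_m(K)}+\sum_{m\ \mathrm{low}}\frac{\|\chi W^{|m|}q_m\|_{H^1}}{\al_m(K)}\les\frac1K .
\]
Moreover $\|\chi W^nF_n\|_2\les\al_n(K)$, and $\|F_{\pm1}\|_2+\|q_{\pm1}-\al_{\pm1}\phi\|_{H^1}\les K^3\ep^2\al_{\pm1}$.
\end{lemma}

\begin{proof}
For $j\ge1$, put $\sigma_{m,j}=\min(|m|,j)$ and $\beta_{m,j}=\max(\al_m(K),(K\ep)^j)$. By \eqref{alg}, $\prod\beta_{m_i,j}\le\beta_{m,j+1}\le\beta_{m,j}$ for every triple. Define
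\[
X_j=\sum_m\frac{\|W^{\sigma_{m,j}}q_m\|_6}{\beta_{m,j}},\qquad Z_j=\sum_{m\ \mathrm{low}}\frac{\|\chi W^{\sigma_{m,j}}q_m\|_{H^1}}{\beta_{m,j}} .
\]
The bound for $L_3^2u$ in \eqref{der} gives $X_1\les1/K$. We argue by induction, estimating products in $L^2$ by three $L^6$ norms.

Suppose $j\ge n/2-1$. If a triple has no low index, then all $m_i\ge n/2$, and $|m|\le\max(m_1+m_3,m_2)$. Hence $\sum\sigma_{m_i,j}\ge\sigma_{m,j}+n/2-1$, and by \eqref{chi} the excess weight dominates $\chi$. If the triple has a low index, we place $\chi$ on that factor. Thus \eqref{agmon} gives
\[
Z_j\les1/K+X_j^3+X_j^2Z_j .
\]
The last term can be absorbed when $X_j$ is small. To justify this, first replace $\chi$ by $\min(\chi,A)$, which makes the right side finite.

Now let $j\ge1$ be arbitrary. We estimate $X_{j+1}$, writing $\sigma=\sigma_{m,j+1}$. For low $m$, use \eqref{agmon} and $\sigma\le\sum\sigma_{m_i,j}$. For high $m$, use Lemma \ref{high}. The extra factor $r$ is harmless if $\sum\sigma_{m_i,j}\ge\sigma+1$. If this inequality fails, then all $|m_i|<j$, and $\sum|m_i|=m=\sigma$. So $m_2$ is negative, hence low, and $j\ge n/2-1$. By \eqref{chi}, $\sigma^{-1/2}r\les\chi$, and we place $\chi$ on $q_{m_2}$. Altogether,
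\[
X_{j+1}\les1/K+X_j^3+1_{j\ge n/2-1}X_j^2Z_j .
\]
For large $K$, the induction gives $X_j\les1/K$ for all $j$, and $Z_j\les1/K$ for $j\ge n/2-1$. Let $j\to\infty$.

The bound for $F_n$ follows from the same division of triples. The last bound follows from \eqref{agmon} and \eqref{alg}, since $d\ge2$ when $|m|=1$.
\end{proof}

We now fix $K$, large enough for the absorption in the next lemma. Put $\hat\al_m=\al_m(2K)$ and $\beta_m=\hat\al_m(2K\ep)^{-(|m|-n)_+}$. By \eqref{alg},
\begin{equation}\label{alg2}
\beta_{m_1}\hat\al_{m_2}\hat\al_{m_3}\le\beta_m ,
\end{equation}
and the same holds with $\beta$ on either of the other indices.

\subsection{The harmonics are almost positive}

Let $q^-=\max(-q,0)$, and define
\[
s_m=\sum_{\text{triples}}\big(q_{m_1}^-|q_{m_2}q_{m_3}|+q_{m_2}^-|q_{m_1}q_{m_3}|+q_{m_3}^-|q_{m_1}q_{m_2}|\big).
\]
Then, for each triple,
\begin{equation}\label{sign}
F_m+s_m\ge\max(0,q_{m_1}q_{m_2}q_{m_3}).
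\end{equation}
This is where the focusing sign is used.

\begin{lemma}\label{neg}
Let $0<\mu<1$, $A_1\ge1$ and $R=A_1n$. If $\ep$ is sufficiently small, depending on $\mu$ and $A_1$, then
\[
\sum_m\beta_m^{-1}\|q_m^-\|_{L^6(B_R)}\le\mu^n,\qquad\|W^ns_n\|_{L^{6/5}(B_R)}\le(2\mu)^n\hat\al_n .
\]
\end{lemma}

\begin{proof}
Let $R'=A_2n$ with $A_2\ge2A_1$. Let $\kappa$ be a radial cutoff, equal to $1$ on $B_{R'/2}$ and supported in $B_{R'}$. Put
\[
\wt W=\max\Big(1,\frac{r/r_0}{1+r^2/R^2}\Big),\qquad\Theta=|m|\log\wt W,\qquad G_m=\kappa e^\Theta q_m^- .
\]
Then $1\le\wt W\le W$, and $\wt W\ge W/2$ on $B_R$. For large $n$, the set $\{\wt W=1\}\cap B_{R'}$ lies in $B_{2r_0}$. Where $\wt W>1$,
\[
\frac{m^2}{r^2}-\Theta'^2=\frac{4m^2R^2}{(R^2+r^2)^2}.
\]
For high $m$ and $r\le R'$, this is at least $A_1^2/(A_1^2+A_2^2)^2$. Choose $\delta>0$ so small that this number exceeds $\omega_m$ for $m\le(1+\delta)n$. Hardy's inequality then gives
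\[
\wei{G_m,(H_m-\omega_m-\Theta'^2)G_m}\gtrsim\|\nabla G_m\|_2^2
\]
for these high $m$, with an absolute constant. For low $m$, the same bound is contained in \eqref{coer}. Its side condition for $|m|=1$ holds because $G_m$ is supported where $q_m<0$, and $\|\phi\|_{L^2(q_m<0)}\le\|q_m/\al_m-\phi\|_2$ is small.

Test \eqref{chan} against $-\kappa^2e^{2\Theta}q_m^-$ and use $-F_m\le s_m$. For $|m|\le(1+\delta)n$, we obtain
\begin{equation}\label{kato}
\|G_m\|_6\les\|\kappa\wt W^{|m|}s_m\|_{6/5}+\|\wt W^{|m|}q_m\|_{L^2(R'/2<r<R')} .
\end{equation}
Let $P=\sum_m\|G_m\|_6/\beta_m$, which is finite by Lemma \ref{upper}. That lemma also gives
\[
\sum_m\hat\al_m^{-1}\|W^{|m|}q_m\|_{L^3(B_{R'})}\les K^{-1}\big(1+R'^{1/2}2^{-n/2}\big)\les K^{-1},
\]
where we use the $H^1$ bound for low $m$ and H\"older's inequality for high $m$. By \eqref{alg2},
\begin{equation}\label{ssum}
\sum_m\beta_m^{-1}\|\kappa\wt W^{|m|}s_m\|_{6/5}\les K^{-2}P .
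\end{equation}
In the last term of \eqref{kato}, low modes gain the factor $\chi^{-1}$ and high modes gain $(\wt W/W)^{n/2}$. The modes $|m|>(1+\delta)n$ contribute at most $C(2K\ep)^{\delta n}$ to $P$. After absorbing \eqref{ssum}, we get
\[
P\les R'\big(1+A_2^2/4\big)^{-\gamma n}+R'\big(1+A_2^2/(4A_1^2)\big)^{-n/2}+(2K\ep)^{\delta n}.
\]
Choose $A_2$ large, then $\delta$ as above, and then $\ep$ small. This gives $P\le\mu^n$. The second assertion follows from \eqref{ssum}.
\end{proof}

\subsection{A lower bound}

Fix a smooth solid torus $D$ about the axis, with closure in $\{2<r<3,\ \rho>r/2\}$.

\begin{lemma}\label{lower}
There is $c_1>0$, depending only on $V$, such that if $\mu$ and then $\ep$ are small enough, then
\[
\int_D(F_n+s_n)\ge c_1^n\al_n .
\]
\end{lemma}

\begin{proof}
Interior regularity for \eqref{chan} and Lemma \ref{upper} give $\|q_m\|_{H^2(D)}\les m^2\al_m(K)$. Hence $\sum\|q_m\|_{W^{1,6}(D)}/\hat\al_m\les1$. In the same way, $q_{\pm1}\gtrsim\al_{\pm1}$ on $D$. The inequality $\|g\|_\infty^2\les\|g\|_6\|g\|_{W^{1,6}}$ and Lemma \ref{neg} give
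\[
\sum_m\beta_m^{-1}\|q_m^-\|_{L^\infty(D)}\les\mu^{n/2}.
\]
By \eqref{alg2}, there is $\tau=C\mu^{n/2}\le1$ such that $q_m^-+s_m\le\frac12\tau\hat\al_m$ on $D$ for $|m|\le n$. Put $\wt q_m=q_m+\tau\hat\al_m$. Then $\wt q_m\ge\frac12\tau\hat\al_m>0$ and $|q_m|\le3\wt q_m$.

For $3\le|m|\le n$, write $|m|=k_1+k_2+k_3$, with positive odd $k_i$ differing by at most $2$. Then $k_i\ge|m|/7$, and $(m_1,m_2,m_3)=\operatorname{sgn}(m)(k_1,-k_2,k_3)$ is a triple with $d=0$. By \eqref{sign}, on $D$,
\begin{equation}\label{triple}
\wt q_{m_1}\wt q_{m_2}\wt q_{m_3}\le F_m+s_m+C\tau\hat\al_m\le-\Delta\wt q_m+Cm^2\wt q_m .
\end{equation}
Fix a real $\eta\in C_c^\infty(D)$ with $\int\eta^2=1$. Picone's inequality $\int\eta^2(-\Delta\wt q_m)/\wt q_m\le\int|\nabla\eta|^2$ gives
\[
\int\eta^2\,\wt q_{m_1}\wt q_{m_2}\wt q_{m_3}/\wt q_m\le Cm^2 .
\]
By Jensen's inequality, the numbers $d_m=\int\eta^2\log(\al_m/\wt q_m)$ satisfy $d_m\le\sum d_{m_i}+\log(Cm^2)$. If $C'$ is large, then $d'_m=d_m+\log(C'm^2)$ satisfies $d'_m\le\sum d'_{m_i}$. As $d_{\pm1}\le C$, induction gives $d_m\le C|m|$.

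Apply Jensen's inequality once more, in \eqref{triple} with $m=n$:
\[
\int\eta^2(F_n+s_n)\ge e^{-Cn}\al_n-C\tau(2K)^n\al_n .
\]
For small $\mu$, the second term is at most half the first. Since $F_n+s_n\ge0$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

Let $\nu^2=n(n+1)$, and let $g$ be the solution of
\[
g''=(\nu^2r^{-2}+V-\omega_n)g
\]
which is regular and positive near $0$. Normalize it so that $\mathfrak e=g'^2+(\nu^2r^{-2}+\omega_n)g^2$ equals $1$ at $r=1$.

Since $\omega_n=O(1/n)$, the coefficient $\nu^2r^{-2}+V-\omega_n$ is positive for $r\le R=A_1n$ when $n$ is large. On this interval $g$ is positive, increasing and convex. In particular $g\le r$ on $[0,1]$, and $g\ge g(1)+g'(1)\gtrsim1/n$ on $[2,3]$. Also
\[
\mathfrak e'\le(2\nu/r+r|V|/\nu)\mathfrak e,
\]
so $|g|\les r^{\nu+1}$ for all $r\ge1$. Thus $\Upsilon=r^{-1}g(r)(\rho/r)^n$ satisfies
\[
\Upsilon\ge0\ \text{ on }B_R,\qquad\Upsilon\ge3^{-n}\ \text{ on }D,\qquad|\Upsilon|\les(r_0W)^{n+1}\ \text{ on }\R^3 .
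\]

The function $\Upsilon e^{in\theta}$ is a generalized eigenfunction of $H$ with energy $\omega_n>0$. The functions $g$ and $g'$ are bounded, and $Q\in H^1$. So the Wronskian in the channel $\ell=n$ vanishes along a sequence $r\to\infty$, and \eqref{chan} gives
\[
\int\Upsilon F_n=0 .
\]
On the other hand, Lemmas \ref{upper}, \ref{neg} and \ref{lower} give
\begin{align*}
\int\Upsilon F_n&\ge\int_D\Upsilon(F_n+s_n)-\int_{B_R}\Upsilon s_n-\int_{r>R}|\Upsilon F_n|\\
&\ge(c_1/3)^n\al_n-C_2^n\al_n\Big(\mu^n\|W\|_{L^6(B_R)}+\|W/\chi\|_{L^2(r>R)}\Big),
\end{align*}
where $C_2$ depends only on $V$. The bracket is at most $CR^3\big(\mu^n+(1+A_1^2)^{-\gamma n}\big)$. Choose $\mu$ small, $A_1$ large, and then $\ep$ small, so that $n$ is large. The right side is then positive, a contradiction. Together with Proposition \ref{releq}, this proves the theorem. \qed

\section{Proof of Theorem \ref{main}}\label{pf}

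Let $\sup_t\|\psi(t)\|_{H^1}\le\ep$. Time norms are now over $[0,\infty)$. Let $v$ be the odd part of $\psi$, and put $z=P_1v$ and $z_0=\wei{\phi_0,\psi}$. Write
\[
\psi=Q^0+\xi+v,\qquad Q^0=Q[z_0\phi_0],\qquad h=i\dot z_0-E(z_0\phi_0)z_0 .
\]
Then $\xi$ is even and $\xi=P_c\xi$. For odd solutions we set $z_0=Q^0=\xi=0$ and skip Section \ref{even}. We denote by $N_e$ and $N_o$ the even and odd parts of $N$.

\subsection{Decay of the mixed interaction}\label{even}

Let $X=L^4+L^\infty$ and $\mathfrak m(t)=\|v(t)\|_X$.

\begin{lemma}\label{golden}
Under A1--A3,
\[
\|\xi\|_{L^2L^6}+\|(i\partial_t-H)\xi\|_{L^2L^{6/5}}+\|h\|_{L^2}+\|z_0\mathfrak m^2\|_{L^2}\les\ep .
\]
\end{lemma}

\begin{proof}
We work on an interval $[0,t_1]$, extend functions by zero, and prove bounds independent of $t_1$.

\emph{The odd part.} Let $k(t)=\min(t^{-3/4},t^{-3/2})1_{t>0}$. This bounds the norm of $e^{-itH}P_c$ from $L^1\cap L^{4/3}$ to $X$. Also $\|N_o(\psi)\|_{L^1\cap L^{4/3}}\les\ep^2\mathfrak m$. Since $k*k\les k$, iterating Duhamel's formula gives
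\begin{equation}\label{vc}
\|P_cv(t)\|_X\les f(t)+\ep^2\wt z(t),\qquad\wt z=k*|z|,\qquad\|f\|_{L^2\cap L^\infty}\les\ep .
\end{equation}
Here $f=f_0+k*f_0$, with $f_0(t)=\|e^{-itH}P_cv(0)\|_6$.

\emph{The even part.} We have $h=\wei{\phi_0,N_e(\psi)-N(Q^0)}$ and
\[
(i\partial_t-H)\xi=P_c(N_e(\psi)-N(Q^0))-iD\Phi[-ih\phi_0],
\]
where
\[
N_e(\psi)-N(Q^0)=\lambda\big(2|v|^2Q^0+v^2\overline{Q^0}\big)+O\big((|Q^0|^2+|\xi|^2+|v|^2)|\xi|\big).
\]
Put $\mathcal I=\|z_0|z|^2\|_{L^2}$ and $\mathcal J=\|z_0(\mathfrak m+\wt z)^2\|_{L^2}$. By the Strichartz estimates, all the quantities in the lemma are $O(\ep+\mathcal J)$, and $\|h\|_{L^2}\les\ep^3+\mathcal J$.

\emph{Comparison of $\mathcal J$ with $\mathcal I$.} Let $h^*$ be the Hardy--Littlewood maximal function of $h$. We claim that
\begin{equation}\label{max}
|z_0|\wt z^2\les k*(|z_0||z|^2)+\ep^2h^* .
\end{equation}
Fix $t$ with $z_0(t)\neq0$, and let $\tau$ be the least number such that $|z_0(t-\tau)|=|z_0(t)|/2$. By Cauchy--Schwarz, the times $s>t-\tau$ in the integral $\wt z(t)$ give the first term. If there is no such $\tau\le t$, we are done. Otherwise the remaining times contribute $O(\ep\tau^{-1/2})$ to $\wt z(t)$, while
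\[
|z_0(t)|\le2\int_{t-\tau}^t|h|\les\tau h^*(t).
\]
This proves \eqref{max}. With \eqref{vc}, it gives $\mathcal J\les\mathcal I+\ep^3+\ep^2\|h\|_{L^2}$. Hence $\mathcal J\les\mathcal I+\ep^3$.

\emph{The Golden Rule.} Regarding $z$ as a function in $\bV$, let $F_0=\lambda\phi_0(2z_0|z(x)|^2+\bar z_0z(x)^2)$. By \eqref{vc}, the source in the equation for $\xi$ equals $P_cF_0$, up to an error $O(\ep^3+\ep^2\mathcal J)$ in $L^2L^{6/5}$. Since $\xi$ is bounded in $L^2$, Duhamel's formula gives
\begin{equation}\label{flux}
\Big\|\int_0^{t_1}e^{isH}P_cF_0(s)\,ds\Big\|_2\les\ep+\ep^2\mathcal J .
\end{equation}
The part of $F_0$ with angular momentum two is $\lambda\phi_0\varphi^2\,x\cdot(A+B)x$. Here $A$ and $B$ are the symmetric traceless parts of $2z_0\,z\otimes\bar z$ and $\bar z_0\,z\otimes z$. Note that $|B|\sim|z_0||z|^2$. By rotation invariance, the square of the norm in \eqref{flux} is at least
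\[
c\int|\hat A(\omega)+\hat B(\omega)|^2\varrho(\omega)\,d\omega,
\]
where $\hat B(\omega)=\int_0^{t_1}e^{is\omega}B(s)\,ds$, $\hat A$ is defined likewise, and $\varrho$ is the spectral density of $\phi_0\phi_+^2$. By the limiting absorption principle, $\varrho$ is continuous on $(0,\infty)$. By \eqref{FGR}, it is bounded below on an interval $U\subset(0,\infty)$ centred at $2e_1-e_0$.

We have $|i\dot z-e_1z|\les\ep^2\mathfrak m$. It follows that
\[
\|(i\partial_t-2e_1+e_0)B\|_{L^2(0,t_1)}+\|(i\partial_t-e_0)A\|_{L^2(0,t_1)}\les\ep^2\mathcal J+\ep^5 .
\]
Integrating by parts, with boundary terms $O(\ep^3)$, we get
\[
\|\hat B\|_{L^2(\R\setminus U)}+\|\hat A\|_{L^2(U)}\les\ep^2\mathcal J+\ep^3 .
\]
Plancherel's theorem and \eqref{flux} now give $\mathcal I\les\ep+\ep^2\mathcal J$. Hence $\mathcal J\les\ep$.
\end{proof}

\subsection{Asymptotic compactness}

\begin{lemma}\label{compact}
There is $\psi_+\in H^1$ such that $\psi(t)-e^{it\Delta}\psi_+$ is precompact in $H^1$ as $t\to\infty$. Its limit points have $Y$-norm $O(\ep)$.
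\end{lemma}

\begin{proof}
Fix $t_1$. By Lemma \ref{Kest} and \eqref{prod}, the equation
\[
y=\K\big(1_{[0,t_1]}(Vv+N_o(Q^0+y))\big)
\]
has an odd solution with $\|y\|_{L^\infty Y}\les\ep$, obtained by contraction. Subtract it from the formula \eqref{inout} for $v$. The Strichartz estimates give, on $[0,t_1]$,
\[
\|v-y\|_{L^2L^6}\les\ep+\ep^2\big(\|v-y\|_{L^2L^6}+\|\xi\|_{L^2L^6}\big).
\]
Let $t_1\to\infty$ and take a weak limit. We obtain a function $B=Q^0+y$ with
\[
\|B\|_{L^\infty Y}+\|\psi-B\|_{L^2L^6}\les\ep .
\]

We next record a linear fact. Suppose that $w\in L^\infty L^2$ solves $(i\partial_t+\Delta)w=F_1+F_2$, with $F_1\in L^2L^{6/5}$ and $F_2\in L^\infty L^2_3$. By the dispersive and Strichartz estimates, $e^{-it\Delta}w(t)$ has a weak limit $w_+$. Suppose also that $F_2$ is odd, or has frequencies bounded away from zero, so that Lemma \ref{Kest} applies. Letting $t_1\to\infty$ in \eqref{inout} gives
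\[
w(t)-e^{it\Delta}w_+=\Pi_-e^{it\Delta}(w(0)-w_+)+\K(1_{t>0}F_1)+\K(1_{t>0}F_2).
\]
The first term tends to zero in $L^2$, by \eqref{prop} and density. So does the second, as one sees by approximating $F_1$ by functions with compact support in time. Thus
\begin{equation}\label{asym}
w(t)-e^{it\Delta}w_+=\K(1_{t>0}F_2)(t)+o_{L^2}(1).
\end{equation}

Apply \eqref{asym} to $\xi$, with $F_2=0$, and to $v$, with $F_2=Vv+N_o(B)$. For the weak limit $\psi_+$ of $e^{-it\Delta}\psi(t)$, we find that $\psi(t)-e^{it\Delta}\psi_+$ is a function of size $O(\ep)$ in $Y$, plus $o_{L^2}(1)$. Bounded subsets of $Y$ are precompact in $L^2$.

Finally, $\nabla\psi$ solves an equation of the same type, with
\[
F_1=(N'(\psi)-N'(B))\nabla\psi,\qquad F_2=\nabla(V\psi)+N'(B)\nabla\psi .
\]
Indeed $\|F_1\|_{6/5}\les\ep^2\|\psi-B\|_6$. Applying \eqref{asym} to $D_{>\mu}\nabla\psi$, we get
\[
\limsup_{t\to\infty}\|D_{>\mu}\nabla(\psi(t)-e^{it\Delta}\psi_+)\|_2\les\mu^{-1}.
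\]
This gives precompactness in $H^1$.
\end{proof}

\subsection{Identification of the limit}

Let $\mathcal A$ be the set of limit points in Lemma \ref{compact}. It is compact and connected. Take a sequence $t_j\to\infty$ defining an element of $\mathcal A$. By the Arzel\`a--Ascoli theorem, a subsequence of $\psi(t_j+\cdot)$ converges in $C_{\rm loc}(\R;L^2_{\rm loc})$ to a solution $u$ of \eqref{NLS}. Free waves tend weakly to zero, so $u(0)$ is the given element and $u(t)\in\mathcal A$ for all $t$. In particular $\|u\|_{L^\infty Y}\les\ep$.

By Lemma \ref{golden}, the quantities $\xi$, $h$ and $z_0v$ vanish for $u$. So $|z_0|$ is constant. If $z_0\ne0$, then $u$ is a ground state. If $z_0=0$, then $u$ is odd, and by Theorem \ref{rigid} it is zero, a real excited state or a vortex.

By precompactness, and since free waves tend to zero weakly and in $L^4$, every $Q\in\mathcal A$ satisfies
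\[
\M[\psi]=\M[Q]+\|\psi_+\|_2^2,\qquad\E[\psi]=\E[Q]+\tfrac12\|\nabla\psi_+\|_2^2 .
\]
Thus all elements of $\mathcal A$ have the same mass. If this mass is zero, then $\mathcal A=\{0\}$. Otherwise, the small standing waves of that mass on the three branches form at most three disjoint compact $\G$-orbits. The connected set $\mathcal A$ lies in one of them. This proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{select}]
Consider the small odd data whose energy is less than that of the vortex of the same mass. They form an open set. Along the vortex branch, the energy is negative and decreases with the mass. By the mass and energy identities of Theorem \ref{main}, the limit $Q$ for such data is neither zero nor a vortex.

Now let $\wt Q=Q[a\phi_+]$, with $a>0$ small. Its frequency is $E=e_1-Ia^2+O(a^4)$. Let $\psi_s$ be the positive multiple of $\wt Q+s\phi_-$ with the same mass as $\wt Q$. We have $\wei{\wt Q,\phi_-}=0$ and $\int\wt Q^2\bar\phi_-^2=0$, and $\wt Q$ is a critical point of $\E-\frac12E\M$. Therefore
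\[
\E[\psi_s]-\E[\wt Q]=\frac{s^2}2\Big(e_1-E-2\int|\wt Q|^2|\phi_-|^2\Big)+O(s^3)=-\frac{s^2}2\big(Ia^2+O(a^4)\big)+O(s^3).
\]
So $\psi_s$ lies in the open set for small $s\ne0$. The other vortices are obtained by applying $\G$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{A} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.
\bibitem{C} S. Cuccagna, The Hamiltonian structure of the nonlinear Schr\"odinger equation and the asymptotic stability of its ground states, \emph{Comm. Math. Phys.} 305 (2011).
\bibitem{CM1} S. Cuccagna and M. Maeda, On small energy stabilization in the NLS with a trapping potential, \emph{Anal. PDE} 8 (2015).
\bibitem{CM2} S. Cuccagna and M. Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, arXiv:2004.01366.
\bibitem{CM3} S. Cuccagna and M. Maeda, On orbital instability of spectrally stable vortices of the NLS in the plane, arXiv:1508.03146.
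\bibitem{E} V. Enss, Asymptotic completeness for quantum mechanical potential scattering I, \emph{Comm. Math. Phys.} 61 (1978).
\bibitem{GW} Z. Gang and M. I. Weinstein, Dynamics of nonlinear Schr\"odinger/Gross--Pitaevskii equations: mass transfer in systems with solitons and degenerate neutral modes, \emph{Anal. PDE} 1 (2008).
\bibitem{GS} M. Goldberg and W. Schlag, Dispersive estimates for Schr\"odinger operators in dimensions one and three, \emph{Comm. Math. Phys.} 251 (2004).
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves, \emph{Int. Math. Res. Not.} (2004).
\bibitem{GP} S. Gustafson and T. V. Phan, Stable directions for degenerate excited states of nonlinear Schr\"odinger equations, \emph{SIAM J. Math. Anal.} 43 (2011).
\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).
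\bibitem{S} I. M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, \emph{Comm. Math. Phys.} 153 (1993).
\bibitem{SW} A. Soffer and M. I. Weinstein, Selection of the ground state for nonlinear Schr\"odinger equations, \emph{Rev. Math. Phys.} 16 (2004).
\bibitem{T1} T. Tao, On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation, arXiv:math/0309428.
\bibitem{T2} T. Tao, A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential, arXiv:0805.1544.
\bibitem{TY} T.-P. Tsai and H.-T. Yau, Classification of asymptotic profiles for nonlinear Schr\"odinger equations with small initial data, \emph{Adv. Theor. Math. Phys.} 6 (2002).
\bibitem{Z} Y. Zhang, S. Skupin et al., Azimuthons in weakly nonlinear waveguides of different symmetries, arXiv:1010.3664.
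\end{thebibliography}

\end{document}
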